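\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title[Nearby Lagrangians in plumbings]{Homotopy equivalence of nearby Lagrangians in plumbings and fiber-wise Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed connected exact Lagrangian in a plumbing of cotangent bundles of closed aspherical manifolds of dimension at least three is homotopy equivalent to a smoothing of a connected union of zero-sections. Nothing is assumed about its Maslov class or its fundamental group. For arbitrary zero-sections whose fundamental groups are not virtually free, and vanishing Maslov class, we obtain a homology equivalence and an isomorphism of fundamental groups.

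Following Kragh, we treat fiber-wise Floer homology as a local system on the base. The new step uses commutativity of the cup product, with supports in the universal cover, to show that this local system has rank at most one.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $M_i$, $i\in I$, be finitely many closed connected manifolds of dimension $n\geq 3$. Let $N$ be a connected space obtained from their disjoint union by identifying finitely many disjoint pairs of points, called \emph{nodes}. Let $W$ be the corresponding plumbing of the $T^*M_i$, and let $L\subset W$ be a closed exact Lagrangian. Thus $W$ is the model neighborhood of an immersed Lagrangian $N$ with transverse double points. When there are no nodes, $L\to N$ is a homotopy equivalence. This is due to Abouzaid \cite{Ab} and Kragh \cite{Kr13}, after Fukaya, Seidel and Smith \cite{FSS} and Nadler \cite{Na}. (The conclusion cannot be improved to Hamiltonian isotopy \cite{OAI}.) Husin and Kragh \cite{HK} obtained a homology equivalence after certain subcritical handle attachments.

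The problem with nodes was taken up by Abouzaid and Smith \cite{AS}. They proved that in the plumbing of two spheres at one point every closed exact Lagrangian with vanishing Maslov class is a homotopy sphere. Further results on plumbings of spheres are in \cite{Ri,Se12}, and the Fukaya categories of general plumbings are studied in \cite{KL,JKL}. We know of no classification when the $M_i$ have infinite fundamental groups, not even for two tori and vanishing Maslov class. The purpose of this paper is to give one.

For $S\subset I$ let $N_S\subset N$ be the union of the $M_i$ with $i\in S$. A \emph{smoothing} of $N_S$ is a closed manifold obtained by replacing each point where two branches of $N_S$ meet by a neck $S^{n-1}\times[0,1]$. If $N_S$ is connected, this is a connected sum of the $M_i$, $i\in S$, and of one $S^{n-1}$-bundle over $S^1$ for each independent cycle in the plumbing graph of $N_S$.

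\begin{theorem}\label{thm:1}
Assume that all $M_i$ are aspherical, and let $L\subset W$ be a closed connected exact Lagrangian. Then there is a non-empty $S\subset I$ with $N_S$ connected such that $L$ is homotopy equivalent to a smoothing of $N_S$. Moreover, $[L]=\sum_{i\in S}[M_i]$ in $H_n(W;\F_2)$, and $\pi_1L\to\pi_1W$ is injective with image conjugate to $\pi_1N_S$.
\end{theorem}

For example, in the plumbing of two aspherical manifolds at one point, $L$ is homotopy equivalent to $M_1$, to $M_2$, or to a connected sum of the two. Most of the proof needs much less than asphericity. (Finite groups count as virtually free.)

\begin{theorem}\label{thm:2}
Assume that no $\pi_1M_i$ is virtually free. Let $L\subset W$ be a closed connected exact Lagrangian whose Maslov class vanishes for some quadratic volume form on $W$. Then the conclusions of Theorem~\ref{thm:1} hold, with the homotopy equivalence replaced by a map to the smoothing which induces isomorphisms on $\pi_1$ and on integral homology.
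\end{theorem}

\begin{remark}
Lagrangian surgery \cite{Po} turns $N_S$ into an embedded Lagrangian smoothing. If the plumbing graph is a tree, this is exact, because its first homology is generated by loops in the zero-sections. So every $S$ with $N_S$ connected then occurs. For $n=3$, prime decomposition and geometrization show that the Lagrangian in Theorem~\ref{thm:1} is diffeomorphic to a smoothing of $N_S$.
\end{remark}

\begin{remark}
Some hypothesis on the $M_i$ is needed. If $M_1$ is an odd-dimensional sphere meeting $M_2$ once, then iterated Dehn twists of $M_2$ have every possible degree over $M_1$. We prove nothing about such plumbings. We also do not know whether the Maslov assumption in Theorem~\ref{thm:2} can be dropped, or whether the map in that theorem is always a homotopy equivalence.
\end{remark}

Our starting point is Kragh's argument in \cite{Kr15}. There the Floer homology of $L$ with itself is assembled from a local system on the base, the fiber-wise Floer homology. Its lowest degree survives in a Serre spectral sequence, so by duality it is concentrated in degree zero. A count then shows that it has rank one, and local systems of infinite rank on $L$ control the fundamental group. In a plumbing the fiber-wise Floer homology is a local system only away from the nodes. The nodes can cancel the extreme classes, and both the concentration and the count break down.

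We repair this by using classes supported on hypersurfaces in the universal cover of $M_i$, which can avoid the nodes. The comparison with $H^*(L)$ moves supports by a bounded distance only, so the nodes cannot cancel such classes. One hypersurface gives back the concentration in a single degree. For the rank, let $V$ be the Floer homology of $L$ with a cotangent fiber. We take two crossing hypersurfaces carrying endomorphisms $\phi_1$ and $\phi_2$ of $V$. The product of the two classes detects $\phi_1\phi_2$. The cup product on $L$ is commutative, so $\End(V)$ is commutative and $\dim V\leq 1$. This step needs no grading when $M_i$ is aspherical, which is how we control the Maslov class.

Local systems of infinite rank were brought into Floer theory by Damian \cite{Da} and Abouzaid \cite{Ab}, and the latter also uses coarse geometry on the universal cover. The two hypersurfaces are a coarse relative of the cup products with which Dranishnikov, Katz and Rudyak \cite{DKR} detect non-free fundamental groups.

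The paper is organized as follows. Section~\ref{sec:floer} recalls the Floer theory of plumbings, and Section~\ref{sec:covers} lifts it to covering spaces. Section~\ref{sec:fiber} proves concentration and the rank bound. Section~\ref{sec:nodes} determines what happens at the nodes, and Section~\ref{sec:proof} proves the theorems. From now on no $\pi_1M_i$ is virtually free. This holds for aspherical $M_i$, whose universal covers have one end. We do not assume that $L$ is connected until Section~\ref{sec:nodes}.

\section{Floer homology in plumbings and local coefficients}\label{sec:floer}

We work in one of two settings.
\begin{itemize}
\item[(U)] All $M_i$ are aspherical, the ground field is $k=\F_2$, and complexes are ungraded. There is no further condition on $L$.
\item[(G)] The ground field $k$ is any prime field, and $L$ is graded with respect to a quadratic volume form on $W$. If $k\neq\F_2$, we also fix a background class in $H^2(W;\F_2)$ and a relative pin structure on $L$.
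\end{itemize}
Note that $2c_1(W)=0$, since $H^2(W)=\bigoplus_iH^2(M_i)$. So quadratic volume forms exist.

Let $r:W\to N$ be the standard deformation retraction, and let $M_i^\circ$ be $M_i$ with the nodes removed. Let $C_i$ be a cotangent fiber of $M_i^\circ$ transverse to $L$. We use the following description of the wrapped Fukaya category of $W$. Recall that a local system of complexes on $S^{n-1}$ is a complex with a closed endomorphism of degree $2-n$, its monodromy.

\begin{proposition}[\cite{CDGG,GPS,KL}]\label{prop:descent}
The $C_i$ generate the wrapped Fukaya category of $W$. Its derived category of modules is the category of global sections of a sheaf of dg categories $\cP$ on $N$ of the following form.
\begin{itemize}
\item On $M_i^\circ$ it is locally constant, and its stalk is the derived category of $k$. The stalk of a module at $C_i\cap M_i$ is its value on $C_i$.
\item At a node its stalk is the derived category of diagrams of chain maps
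\[
a:V\to V',\qquad a':V'\to V,\qquad |a|+|a'|=2-n,
\]
with no relations. Such a diagram restricts on the two link spheres to the local systems with fibers $V$ and $V'$ and monodromies $\pm a'a$ and $\pm aa'$.
\end{itemize}
\end{proposition}

Generation is proved in \cite{CDGG,GPS}. The rest is the sectorial descent theorem of \cite{GPS}, applied to cotangent bundles of balls and to the plumbing sectors computed in \cite{KL}. In setting (U) one forgets the degrees. Descent will play the role that the bunching of intersection points has in \cite{Kr15}.

Two modules $P,P'$ thus have a sheaf of morphism complexes $\sHom(P,P')$ on $N$, and $\Hom^*(P,P')=H^*(N;\sHom(P,P'))$. This sheaf is a local system of complexes on each $M_i^\circ$. At a node where the modules are $(V,V',a,a')$ and $(U,U',b,b')$, its stalk is the homotopy fiber of
\begin{equation}\label{eq:node}
\begin{split}
\Hom(V,U)\oplus\Hom(V',U')&\longrightarrow \Hom(V,U')[|a|]\oplus\Hom(V',U)[|a'|],\\
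(\phi,\phi')&\longmapsto(b\phi\mp\phi'a,\ b'\phi'\mp\phi a').
\end{split}
\end{equation}
The diagram category is hereditary, so a diagram is determined up to isomorphism by its cohomology.

Let $E$ be a local system of $k$-vector spaces on $L$, of any dimension. As in \cite{Ab}, the Floer complexes $CF^*(-,(L,E))$ form a module $\Phi(E)$. Its value on $C_i$ is a sum of fibers of $E$ over the finite set $C_i\cap L$. Put $P=\Phi(k)$. We have
\[
HF^*((L,E),(L,E'))\cong H^*(L;\Hom(E,E')),
\]
the Floer product is the cup product, and $\Phi$ is a functor on the category with these morphisms. Since $L$ is an object of the wrapped category, the Yoneda lemma shows that $\Phi$ induces an isomorphism
\begin{equation}\label{eq:serre}
H^*(L;E)\cong H^*(N;\sHom(P,\Phi E)),
\end{equation}
natural in $E$. We call $\sHom(P,\Phi E)$ the \emph{fiber-wise Floer complex}. Equation~\eqref{eq:serre} is our substitute for the Serre spectral sequence of \cite{Kr15}.

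\section{Local systems on covering spaces and supports}\label{sec:covers}

Let $p:\wh W\to W$ be a covering space, not necessarily connected. Let $\wh N$ and $\wh L$ be the preimages of $N$ and $L$.

Floer complexes split according to homotopy classes of chords. All operations count discs, so they respect this splitting. So does the equivalence in Proposition~\ref{prop:descent}, because it is induced by inclusions of simply connected sectors. Hence, for a local system $E$ on $\wh L$, the complexes $CF^*(\wh C,(\wh L,E))$, where $\wh C$ runs over the lifts of the $C_i$, define a section of $p^*\cP$ over $\wh N$. We again call it $\Phi(E)$. For $E=k$ it is the pull back $\wh P$ of $P$.

Choose Riemannian metrics on the $M_i$, and lift the resulting path metric to $\wh N$. Different components are at infinite distance. Write $B_R(Z)$ for the closed $R$-neighborhood of $Z$. A \emph{support family} is a collection $\cZ$ of subsets of $\wh N$ closed under subsets, finite unions and $R$-neighborhoods for all $R$. An example is the family $[Z]$ of sets contained in some $B_R(Z)$. The intersection of two support families is a support family.

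We write $H^*_\cZ$ for the direct limit of the cohomology groups with supports in closed members of $\cZ$. On $\wh L$ we use the preimages of these sets under $r$.

\begin{proposition}\label{prop:supports}
There are isomorphisms
\[
H^*_\cZ(\wh L;E)\cong H^*_\cZ(\wh N;\sHom(\wh P,\Phi E)),
\]
natural in $E$. For $E=k$ they take the cup product $H^*_\cZ\otimes H^*_{\cZ'}\to H^*_{\cZ\cap\cZ'}$ to composition.
\end{proposition}

\begin{proof}
Define a local system $p_\cZ E$ on $L$. Its fiber at $z$ consists of the elements of $\prod_{p(\hat z)=z}E_{\hat z}$ whose support lies over a member of $\cZ$. Transport along a fixed path moves supports a bounded distance, so this is indeed a local system. The same formula defines a push forward $p_\cZ$ for constructible sheaves on $\wh N$ and for sections of $p^*\cP$.

Computing with finite cell decompositions of $L$ and $N$, we get
\[
H^*(L;p_\cZ E)=H^*_\cZ(\wh L;E),\qquad H^*(N;p_\cZ\mathcal F)=H^*_\cZ(\wh N;\mathcal F).
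\]
Since $C_i\cap L$ is finite, $\Phi(p_\cZ E)=p_\cZ\Phi(E)$. Since the stalks of $P$ are finite dimensional,
\[
\sHom(P,p_\cZ\Phi E)=p_\cZ\sHom(\wh P,\Phi E);
\]
at the nodes this follows from \eqref{eq:node}. So the isomorphism is \eqref{eq:serre} for the local system $p_\cZ E$.

The local system $F_\cZ=p_\cZ k$ is defined on all of $W$. Parallel transport in it around the boundary of a disc is trivial, so $\Phi$ commutes with tensoring by $F_\cZ$. The product of $x:P\to P\otimes F_\cZ$ and $y:P\to P\otimes F_{\cZ'}$ is the composite
\[
P\xrightarrow{\ y\ }P\otimes F_{\cZ'}\xrightarrow{x\otimes1}P\otimes F_\cZ\otimes F_{\cZ'}\longrightarrow P\otimes F_{\cZ\cap\cZ'}.
\]
This is $\Phi$ applied to the corresponding composite on $L$, which is the cup product.
\end{proof}

We will use two covers: the universal cover $\wt W$, and the countable disjoint union $\wt W\times\N$. In the second, a single bound $R$ has to serve all the copies at once. This lets us use a sequence of configurations of growing size as one configuration.

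\section{Fiber-wise Floer homology}\label{sec:fiber}

The universal cover $\wt N$ is a union of copies of the $\wt M_i$, which we call \emph{sheets}. They meet at nodes in the pattern of a tree. Every sheet $X$ is unbounded, and the complement $X^\circ$ of its nodes is simply connected because $n\geq3$.

Let $\wt L$ be the full preimage of $L$, and let $E$ be a local system on it. We write
\[
V_X(E)=HF^*(\wt C,(\wt L,E)),
\]
where $\wt C$ is a lift of some $C_i$ meeting $X$. By Proposition~\ref{prop:descent}, up to isomorphism and shift this does not depend on the lift. The cohomology sheaf of $\sHom(\wt P,\Phi E)$ on $X^\circ$ is constant, with fiber $\Hom(V_X(k),V_X(E))$.

For a component $L'$ of $\wt L$, let $k_{L'}$ be the constant local system on $L'$ extended by zero, and let $P_{L'}=\Phi(k_{L'})$. Then $\wt P$ is the locally finite direct sum of the $P_{L'}$.

\begin{lemma}\label{lem:noncompact}
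Each $P_{L'}$ is non-zero, and each component $L'$ is non-compact.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:supports}, with no condition on supports, gives $\Hom^*(\wt P,P_{L'})\cong H^*(L')\neq0$. So $V_X(k_{L'})\neq0$ for some sheet $X$. Then $L'$ meets each of the infinitely many lifts of a fiber that meet $X$. These lifts form a locally finite family.
\end{proof}

Let $Z\subset X^\circ$ be a cooriented hypersurface which is closed in $X$, and let $\mathcal F$ be a sheaf of complexes on $\wt N$ which is locally constant on $X^\circ$. Multiplication by the Thom class takes $\phi\in H^j(Z;\mathcal F)$ to a class
\[
\tau_Z\phi\in H^{j+1}_Z(\wt N;\mathcal F).
\]
The next lemma is the argument of \cite{Kr15} by lowest degree and duality, carried out on such classes.

\begin{lemma}\label{lem:degree}
In setting \textup{(G)}, let $X$ be a sheet with $V_X(k)\neq0$. Then $V_X(k)$ is concentrated in one degree. For every local system $E$ on $\wt L$, the space $V_X(E)$ is concentrated in that same degree.
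\end{lemma}

\begin{proof}
We may assume that $V_X(E)\neq0$. It is bounded, since its complex has finitely many non-zero terms. Let $d$ be the top degree of $V_X(k)$ and $d'$ the bottom degree of $V_X(E)$. We first show that $j=d'-d$ is non-negative.

The lowest cohomology sheaf of $\mathcal F=\sHom(\wt P,\Phi E)$ on $X^\circ$ is in degree $j$, and it is constant. So there is a class $\phi\in H^j(X^\circ;\mathcal F)$ which is non-zero at every point.

For each $m$ choose a compact hypersurface $Z^m\subset X^\circ$ bounding a compact region, and a path $\sigma_m$ in $X^\circ$ from the inside to the outside, with both endpoints at distance greater than $m$ from $Z^m$. A regular level set of a smoothed distance function will do. In $\wt N\times\N$ put $Z=\bigsqcup_m Z^m\times\{m\}$, and consider $\tau_Z\phi$.

This class is non-zero in $H^{j+1}_{[Z]}$. Indeed, otherwise it vanishes with supports in some $B_R(Z)$. For $m>R$, its pull back along $\sigma_m$ then vanishes relative to the endpoints. But this pull back is the value of $\pm\phi$ at a point.

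Proposition~\ref{prop:supports} now gives $H^{j+1}_{[Z]}(\wt L\times\N;E)\neq0$. This group vanishes in negative degrees. It also vanishes in degree zero, because each $B_R(Z^m)$ is compact and the components of $\wt L$ are not. So $j\geq0$. The case $E=k$ shows that $V_X(k)$ is concentrated in degree $d$.

For the opposite inequality, reverse the sign of the symplectic form. The result is again a plumbing of the $T^*M_i$, and it contains $L$. By Poincar\'e duality for Floer complexes \cite[Section 12]{Se08}, the Floer homology of $\wt C$ with $(\wt L,E^\vee)$ in it is the dual of $V_X(E)$, with degree $e$ corresponding to $n-e$. No twist by orientations appears, since the grading orients $\wt L$. The inequality just proved now says that the top degree of $V_X(E)$ is at most $d$.
\end{proof}

The assumption on the groups $\pi_1M_i$ is used in full in the following lemma.

\begin{lemma}\label{lem:cross}
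Let $X$ be a sheet and $m>0$. There are connected cooriented hypersurfaces $Z_1,Z_2\subset X^\circ$, closed in $X$, and a map $u:D^2\to X^\circ$ such that:
\begin{enumerate}
\item $u(\partial D^2)$ is disjoint from $B_m(Z_1)\cap B_m(Z_2)$;
\item $u^{-1}(Z_1)$ and $u^{-1}(Z_2)$ are transverse curves with intersection number $\pm1$;
\item if $X$ is contractible, then $Z_1$ and $Z_2$ are non-compact.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X=\wt M_i$. A finitely presented group is the fundamental group of a finite graph of groups with finite edge groups and finitely generated vertex groups that have at most one end \cite{Du85}. Since $\pi_1M_i$ is not virtually free, it therefore contains a finitely generated subgroup $G$ with one end.

We first work in a Cayley graph of $G$. Let $\ell$ be a bi-infinite geodesic, with halves $\ell_-=\ell(-\infty,0]$ and $\ell_+=\ell[0,\infty)$. Fix a large integer $s$. As $G$ has one end, there is a path from a point $\ell(-t)$ of $\ell_-$ to $\ell_+$ which stays outside the ball of radius $10s$ around $\ell(0)$. Let $\alpha_1$ be this path, stopped when it first comes within distance $s$ of $\ell_+$. Let $\alpha_2$ be a geodesic of length $s$ from that point to a point $\ell(t')$ of $\ell_+$. Then $t'\geq9s$. Let $\alpha_3$ run along $\ell$ from $\ell(t')$ to $\ell(0)$, and let $\alpha_4$ run from $\ell(0)$ to $\ell(-t)$. These four arcs form a loop. The sets
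\[
A_1=\alpha_1\cup\ell(-\infty,-t],\quad A_2=\alpha_2\cup\ell[t',\infty),\quad A_3=\ell_+,\quad A_4=\ell_-
\]
are connected and unbounded, and $A_j$ contains $\alpha_j$. We have $d(A_1,A_3)\geq s$ and $d(A_2,A_4)\geq s$.

Map the Cayley graph $G$-equivariantly to $X^\circ$. The action of $G$ on $X$ is proper. So for large $s$ the images, which we give the same names, are unbounded and satisfy $d(A_1,A_3)>2m+4$ and $d(A_2,A_4)>2m+4$.

A suitable regular level set of a smoothed distance function to $A_1$ avoids the nodes, separates $A_1$ from $A_3$, and has distance greater than $m$ from both. A generic path from $A_1$ to $A_3$ crosses one of its components, say $Z_1$, an odd number of times. Since $X$ is simply connected, $Z_1$ has two sides, and $A_1$ and $A_3$ lie on different sides. Construct $Z_2$ in the same way from $A_2$ and $A_4$, transverse to $Z_1$. Let $u$ be a generic disc in $X^\circ$ bounded by $\alpha_1\alpha_2\alpha_3\alpha_4$.

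Each $\alpha_j$ has distance greater than $m$ from one of $Z_1$, $Z_2$, which gives (1). The curves $u^{-1}(Z_1)$ and $u^{-1}(Z_2)$ separate the two pairs of opposite sides of a square, which gives (2). If $X$ is contractible it has one end, and then no compact hypersurface separates two unbounded sets. This gives (3).
\end{proof}

\begin{proposition}\label{prop:rank}
In both settings, $\dim V_X(k)\leq1$ for every sheet $X$.
\end{proposition}

\begin{proof}
Put $V=V_X(k)$, and let $\phi_1,\phi_2\in\End(V)$. For each $m\in\N$ choose $Z_1^m$, $Z_2^m$ and $u_m$ as in Lemma~\ref{lem:cross}.

We claim that there is a class in $H^*(Z_j^m;\sEnd(\wt P))$ whose value at every point is $\phi_j$. In setting (G), Lemma~\ref{lem:degree} shows that $\sEnd(\wt P)$ is concentrated in degree zero on $X^\circ$. So it is constant there, and the claim follows. In setting (U), the space $X^\circ$ is a contractible $n$-manifold minus a discrete set, so it is $(n-2)$-connected. The connected non-compact $(n-1)$-manifold $Z_j^m$ has the homotopy type of a complex of dimension at most $n-2$. Its inclusion in $X^\circ$ is therefore null-homotopic. So $\sEnd(\wt P)$ is constant on $Z_j^m$, and again the claim follows.

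In $\wt N\times\N$ put $Z_j=\bigsqcup_mZ_j^m\times\{m\}$. We obtain classes
\[
f_j=\tau_{Z_j}\phi_j\in H^*_{Z_j}(\wt N\times\N;\sEnd(\wt P)),
\]
which have degree one in setting (G). The cup product on $\wt L\times\N$ is graded commutative. By Proposition~\ref{prop:supports}, the class $f_1f_2+f_2f_1$ therefore vanishes with supports in $[Z_1]\cap[Z_2]$. So it vanishes with supports in $B_R(Z_1)\cap B_R(Z_2)$ for some $R$.

Fix $m>R$. By Lemma~\ref{lem:cross}(1), the pull back of this class along $u_m$ is zero in
\[
H^*(D^2,\partial D^2;u_m^*\sEnd(\wt P))\cong\End(V).
\]
On the other hand, this pull back is a sum over the points of $u_m^{-1}(Z_1^m\cap Z_2^m)$. Each point contributes its intersection sign times $\phi_1\phi_2-\phi_2\phi_1$. Lemma~\ref{lem:cross}(2) gives $\phi_1\phi_2=\phi_2\phi_1$. Thus $\End(V)$ is commutative.
\end{proof}

\section{The nodes}\label{sec:nodes}

Let $S$ be the set of $i\in I$ with $HF^*(C_i,L)\neq0$. By Proposition~\ref{prop:rank} these groups have dimension one. So $i\in S$ exactly when $C_i\cap L$ has an odd number of points. Thus $S$ does not depend on the setting or on $k$, and
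\begin{equation}\label{eq:class}
[L]=\sum_{i\in S}[M_i]\in H_n(W;\F_2).
\end{equation}
We call a node \emph{inner} if both of its branches belong to $N_S$, and likewise in $\wt N$.

\begin{lemma}\label{lem:nodes}
At every inner node, at least one of the maps $a,a'$ of $P$ is a quasi-isomorphism. Sending $L'$ to the support of $P_{L'}$ is a $\pi_1W$-equivariant bijection from the components of $\wt L$ to the components of the preimage of $N_S$ in $\wt N$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:supports}, the ring $\End^*(\wt P)\cong H^*(\wt L)$ is graded commutative. So its idempotents are central, and there are no non-zero morphisms between complementary summands of $\wt P$.

Suppose that $a$ and $a'$ both vanish on cohomology at an inner node of $\wt N$. Removing this node disconnects $\wt N$. So $\wt P=P'\oplus P''$, with one summand on each side. The sheaf $\sHom(P',P'')$ is supported at the node, and its stalk there is non-zero by \eqref{eq:node}. This is a contradiction. As both cohomologies have dimension one, the first statement follows.

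By Proposition~\ref{prop:rank}, each sheet over $N_S$ lies in the support of exactly one $P_{L'}$. By the first statement, adjacent sheets over $N_S$ belong to the same $L'$. So the support of $P_{L'}$ is a union of components of the preimage of $N_S$, and it is non-empty by Lemma~\ref{lem:noncompact}. It is a single component, because $\End^*(P_{L'})\cong H^*(L')$ has no idempotents other than $0$ and $1$.
\end{proof}

\begin{remark}
The lemma applies to disconnected $L$. It shows that two Lagrangians as in Theorem~\ref{thm:1} must intersect whenever their subspaces $N_S$ do.
\end{remark}

From now on $L$ is connected. Fix a component $L_1$ of $\wt L$, put $P_1=P_{L_1}$, and let $\Sigma$ be the support of $P_1$. The group $\pi_1W$ acts transitively on the components of $\wt L$. So Lemma~\ref{lem:nodes} shows that $N_S$ is non-empty and connected, and that $L_1$ and $\Sigma$ have the same stabilizer. With suitable base points, this says that
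\begin{equation}\label{eq:image}
\text{the image of $\pi_1L\to\pi_1W$ is $\pi_1N_S$.}
\end{equation}
Note that $\pi_1N_S$ is a free factor of $\pi_1W$, and that $\Sigma$ is the universal cover of $N_S$.

\begin{lemma}\label{lem:cohomology}
\leavevmode
\begin{enumerate}
\item In setting \textup{(G)} we have $H^j(L;k)\cong H^j(N_S;k)$ and $H^j(L_1;k)\cong H^j(\Sigma;k)$ for $j\leq n-2$.
\item In either setting with $k=\F_2$, the total dimension of $H^*(L;\F_2)$ equals that of $H^*(L_0;\F_2)$ for any smoothing $L_0$ of $N_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
The sheaf $\sEnd(P)$ is supported on $N_S$. Away from the inner nodes, the unit $k\to\sEnd(P)$ is an isomorphism on $N_S$. This follows from Proposition~\ref{prop:rank}, and from \eqref{eq:node} at nodes with only one branch in $N_S$.

Now consider the diagrams in which $a$ is invertible. Restriction to either link sphere is an equivalence from the category of these to the category of local systems on $S^{n-1}$. The same holds when $a'$ is invertible. So at an inner node, both restriction maps from the cohomology of the stalk of $\sEnd(P)$ to $H^*(S^{n-1};k)$ are ring isomorphisms.

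In setting (G), the cone of the unit is therefore supported at the inner nodes and lies in degree $n-1$. The same holds for $\sEnd(P_1)$ on $\Sigma$. This proves (1), by \eqref{eq:serre} and Proposition~\ref{prop:supports}.

For (2), let $M_i^\bullet$ be $M_i$ with the inner nodes removed. The Mayer--Vietoris sequence for $\sEnd(P)$ is an exact triangle
\[
H^*(L;\F_2)\longrightarrow\bigoplus_{i\in S}H^*(M_i^\bullet;\F_2)\longrightarrow\bigoplus_{\text{inner nodes}}H^*(S^{n-1};\F_2).
\]
The second map is the difference of the restrictions to the two links, compared by a ring automorphism of $H^*(S^{n-1};\F_2)$. The only such automorphism is the identity, even without the grading. So this is also the map in the Mayer--Vietoris sequence of $L_0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:1} and~\ref{thm:2}}\label{sec:proof}

Let $L$ be as in either theorem. Choose a retraction $q:N\to N_S$ which maps the other components into a one-dimensional subcomplex, and put
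\[
f=q\circ r|_L:L\to N_S .
\]
As in \cite{Kr15}, we begin in characteristic two, in order to find the structures needed over other fields.

\begin{lemma}\label{lem:branes}
The restriction $H^1(W;\Z)\to H^1(L;\Z)$ is surjective, and $w_1(L)$ and $w_2(L)$ are restrictions of classes on $W$. Hence setting \textup{(G)} is available for every prime field.
\end{lemma}

\begin{proof}
Use setting (U) for Theorem~\ref{thm:1}, and setting (G) with $k=\F_2$ for Theorem~\ref{thm:2}. Coefficients are $\F_2$ unless we say otherwise.

By \eqref{eq:image}, $f$ is surjective on $\pi_1$, so $f^*$ is injective on $H^1$. It is also injective on $H^j(N_S)=\bigoplus_{i\in S}H^j(M_i)$ for $2\leq j\leq n-1$. Indeed, suppose that $y$ is non-zero on $M_i$. Choose $y'\in H^{n-j}(N_S)$ which vanishes on the other components and has $\langle yy',[M_i]\rangle=1$. Then $\langle f^*(yy'),[L]\rangle=1$ by \eqref{eq:class}.

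Let $L_0$ be a smoothing of $N_S$. It has the same Betti numbers as $N_S$ in degrees $j\leq n-2$, so $b_j(L)\geq b_j(L_0)$ in these degrees. Poincar\'e duality gives the same inequality for $j=n-1$ and $j=n$. By Lemma~\ref{lem:cohomology}(2) all of these are equalities. So $f^*$ is an isomorphism for $j\leq n-2$. This proves the claim about $w_1$, and the claim about $w_2$ when $n\geq4$. For $n=3$ we have $w_2=w_1^2$.

We have shown that $f_*$ is bijective on $H_1$ and surjective on $H_2$. So the relative group $H_2(f;\F_2)$ vanishes, and the finitely generated group $H_2(f;\Z)$ is finite. The surjection $H_1(L;\Z)\to H_1(N_S;\Z)$ therefore has finite kernel. Thus every class in $H^1(L;\Z)$ is pulled back by $f$, and hence comes from $W$.

Finally, changing the quadratic volume form by a class in $H^1(W;\Z)$ kills the Maslov class of $L$. The obstruction to a pin structure on $L$ is the restriction of a class on $W$, which we take as background class.
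\end{proof}

From here on we work in setting (G).

\begin{lemma}\label{lem:pi1}
The map $\pi_1L\to\pi_1W$ is injective.
\end{lemma}

\begin{proof}
The kernel is $K=\pi_1L_1$. Let $k$ be a prime field, and let $E$ be a $kK$-module. We regard $E$ as a local system on $L_1$, extended by zero to $\wt L$.

First, $V_X(E)=0$ for every sheet $X$ not in $\Sigma$. Indeed, the stabilizer of $L_1$ acts cocompactly on it and preserves $\Sigma$, so $r(L_1)$ lies within a bounded distance of $\Sigma$. The sheet $X$ is unbounded, and a single node separates it from $\Sigma$. So some lift of a fiber meeting $X$ is disjoint from $L_1$. In particular $\sHom(\wt P,\Phi E)=\sHom(P_1,\Phi E)$, and this sheaf is supported on $\Sigma$.

Shift the grading on each sheet $X\subset\Sigma$ so that $V_X(k)$ is in degree zero. By Lemma~\ref{lem:degree}, $V_X(E)$ is in degree zero for all $E$. The Floer complex is an exact functor of $E$, so $V_X$ is an exact functor too.

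At an inner node $e$ of $\Sigma$, name the two sheets $X(e)$ and $Y(e)$ so that the map $a:V_{X(e)}(k)\to V_{Y(e)}(k)$ is invertible. Then $|a|=0$ and $|a'|=2-n<0$. Let $b$ be the corresponding map of $\Phi E$. By \eqref{eq:node}, the stalk of $\sHom(P_1,\Phi E)$ at $e$ is the direct sum of a term in degree $n-1\geq2$ and the kernel of the surjection
\[
V_{X(e)}(E)\oplus V_{Y(e)}(E)\to V_{Y(e)}(E),\qquad (v,v')\mapsto bv-v'.
\]
The kernel is in degree zero. Here we have identified the lines $V_X(k)$ with $k$ so that all the maps $a$ are the identity, which is possible because the sheets form a tree.

Hence the cohomology sheaf in degree one vanishes. The cohomology sheaf in degree zero is the kernel of a surjection from the sum of the constant sheaves $V_X(E)$ on the sheets to the sum of the skyscraper sheaves $V_{Y(e)}(E)$ at the inner nodes. The sheets are simply connected. So Proposition~\ref{prop:supports} gives
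\[
H^1(K;E)=H^1(L_1;E)\cong\coker\Bigl(\prod_{X\subset\Sigma}V_X(E)\longrightarrow\prod_eV_{Y(e)}(E)\Bigr),
\]
naturally in $E$. It follows that $H^1(K;-)$ preserves surjections.

Embed $E$ in an injective module $J$. Then $H^2(K;E)\cong H^1(K;J/E)$, which is a quotient of $H^1(K;J)=0$. So $K$ has cohomological dimension at most one over every prime field. A group of order $p$ has infinite cohomological dimension over $\F_p$, so $K$ is torsion free. A group of cohomological dimension at most one over a field acts on a tree with finite stabilizers \cite{Du79}. Hence $K$ is free.

Finally, Lemma~\ref{lem:cohomology}(1) gives $H^1(K;k)\cong H^1(\Sigma;k)=0$. So $K$ is trivial.
\end{proof}

We now identify $\pi_1L$ with $\pi=\pi_1N_S$, and $L_1$ with the universal cover of $L$.

\begin{lemma}\label{lem:map}
There is a smoothing $L_0$ of $N_S$ and a map $g:L\to L_0$ which is an isomorphism on $\pi_1$, preserves the orientation character, and has degree one.
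\end{lemma}

\begin{proof}
Orient $L_1$. The lift $\wt f:L_1\to\Sigma$ is proper. Its degree over a sheet $X$ is a sum of intersection numbers of $L_1$ with lifts of a fiber. Up to sign, these numbers are Euler characteristics of Floer homology groups. One of the lifts meets $X$ and contributes $\pm1$. The others lie over sheets outside $\Sigma$ and contribute zero. So we can orient the sheets of $\Sigma$ in such a way that all these degrees are $+1$.

An element of $\pi$ preserves all these orientations if it preserves the orientation of $L_1$, and otherwise it reverses all of them. Glue the necks compatibly with the orientations. This rule is $\pi$-invariant, so it defines a smoothing $L_0$ of $N_S$ with the same orientation character as $L$.

The space $N_S$ is homotopy equivalent to $L_0$ with an $n$-cell attached across each neck. The only obstruction to deforming $f$ into $L_0$ lies in
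\[
H^n(L;\pi_n(N_S,L_0))=\bigoplus_{\text{necks}}H^n(L;\Z\pi)=\bigoplus_{\text{necks}}H^n_c(L_1;\Z)=\bigoplus_{\text{necks}}\Z .
\]
Its components are the degrees of $\wt f$ over lifts of these $n$-cells. The locally finite class $\wt f_*[L_1]$ is the sum of the oriented sheets. So it equals the image of $[\wt L_0]$, and these degrees vanish. The resulting map $g$ has degree one. It is an isomorphism on $\pi_1$ because $f$ is.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:1} and~\ref{thm:2}]
The claims about $[L]$ and $\pi_1L\to\pi_1W$ are \eqref{eq:class}, \eqref{eq:image} and Lemma~\ref{lem:pi1}. Let $g$ be as in Lemma~\ref{lem:map}.

Since $g$ has degree one, Poincar\'e duality satisfies $g_*\circ PD\circ g^*=PD$ for all local coefficients on $L_0$. So $g^*$ is always injective. Since $g$ is an isomorphism on $\pi_1$, it induces isomorphisms on homology and cohomology in degrees $0$ and $1$, for all local coefficients. By the same formula, it also does so in degrees $n-1$ and $n$.

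Let $k$ be a prime field and $j\leq n-2$. Lemma~\ref{lem:cohomology}(1) shows that $H^j(L;k)$ and $H^j(L_0;k)$ have the same finite dimension. So the injective map $g^*$ is an isomorphism in these degrees too. As this holds for all prime fields, $g$ is an integral homology equivalence. This proves Theorem~\ref{thm:2}.

Now assume that the $M_i$ are aspherical. Then $\Sigma$ is contractible, and $\wt L_0$ is $(n-2)$-connected. By Lemma~\ref{lem:cohomology}(1), $H_j(L_1;k)=0$ for $0<j\leq n-2$. So the lift $\wt g:L_1\to\wt L_0$ is an isomorphism on $H_j(-;k)$ for $j\leq n-2$. It is one for $j\geq n-1$ as well, by the discussion above with coefficients $k\pi$. This holds for all prime fields, so $\wt g$ is an integral homology equivalence of simply connected spaces. By Whitehead's theorem $g$ is a homotopy equivalence. This proves Theorem~\ref{thm:1}.
\end{proof}

\begin{thebibliography}{99}

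\bibitem{Ab} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. 189 (2012).

\bibitem{AS} M.~Abouzaid and I.~Smith, \emph{Exact Lagrangians in plumbings}, Geom. Funct. Anal. 22 (2012).

\bibitem{CDGG} B.~Chantraine, G.~Dimitroglou Rizell, P.~Ghiggini and R.~Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{Da} M.~Damian, \emph{Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds}, Comment. Math. Helv. 87 (2012).

\bibitem{DKR} A.~Dranishnikov, M.~Katz and Y.~Rudyak, \emph{Small values of the Lusternik--Schnirelmann category for manifolds}, Geom. Topol. 12 (2008).

\bibitem{Du79} M.~J. Dunwoody, \emph{Accessibility and groups of cohomological dimension one}, Proc. London Math. Soc. 38 (1979).

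\bibitem{Du85} M.~J. Dunwoody, \emph{The accessibility of finitely presented groups}, Invent. Math. 81 (1985).

\bibitem{FSS} K.~Fukaya, P.~Seidel and I.~Smith, \emph{Exact Lagrangian submanifolds in simply-connected cotangent bundles}, Invent. Math. 172 (2008).

\bibitem{GPS} S.~Ganatra, J.~Pardon and V.~Shende, \emph{Sectorial descent for wrapped Fukaya categories}, J. Amer. Math. Soc. 37 (2024).

\bibitem{HK} A.~Husin and T.~Kragh, \emph{Local systems and vanishing Maslov class}, arXiv:2410.01586.

\bibitem{JKL} W.~Jeong, D.~Karabas and S.~Lee, \emph{Proper modules over Ginzburg dg algebras and compact Fukaya categories of plumbings}, arXiv:2605.08969.

\bibitem{KL} D.~Karabas and S.~Lee, \emph{The wrapped Fukaya category of plumbings}, arXiv:2405.10783.

\bibitem{Kr13} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol. 17 (2013).

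\bibitem{Kr15} T.~Kragh, \emph{Homotopy equivalence of nearby Lagrangians and the Serre spectral sequence}, Math. Ann. 368 (2017).

\bibitem{Na} D.~Nadler, \emph{Microlocal branes are constructible sheaves}, Selecta Math. 15 (2009).

\bibitem{OAI} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, 2026.

\bibitem{Po} L.~Polterovich, \emph{The surgery of Lagrange submanifolds}, Geom. Funct. Anal. 1 (1991).

\bibitem{Ri} A.~Ritter, \emph{Deformations of symplectic cohomology and exact Lagrangians in ALE spaces}, Geom. Funct. Anal. 20 (2010).

\bibitem{Se08} P.~Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, European Mathematical Society, 2008.

\bibitem{Se12} P.~Seidel, \emph{Lagrangian homology spheres in $(A_m)$ Milnor fibres via $\mathbb{C}^*$-equivariant $A_\infty$-modules}, Geom. Topol. 16 (2012).

\end{thebibliography}

\end{document}
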